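# The reset threshold of a random automaton has exponent 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with high probability, the shortest reset word of a uniformly random binary automaton with $n$ states has length between $\sqrt n\,e^{-22\sqrt{\log n}}$ and $5.34\sqrt n$. The best previous bounds were of order $n^{1/3}$ and $\sqrt{n\log n}$.

## 1. Introduction

A binary automaton on the state set $[n]$ has $2n$ *edges* $(z,\lambda)$, where $z\in[n]$ and $\lambda\in\{a,b\}$. The edge $(z,\lambda)$ leads from $z$ to its *head* $z\lambda$. A *reset word* sends all states to one state, and the *reset threshold* $\operatorname{rt}$ is the least length of such a word.

Throughout, $A$ is the random automaton whose heads are independent and uniform. Logarithms are natural, $n$ is large, and "whp" means with probability $1-o(1)$.

### Previous results

Berlinkov [2] proved Cameron's conjecture that $A$ has a reset word whp. Experiments led Kisielewicz, Kowalski and Szykuła [7] to predict a reset threshold of order $\sqrt n$.

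Nicaud [9] proved the upper bound $O(n\log^3n)$, and Chapuy and Perarnau [5] proved $O(\sqrt n\log n)$, both whp. Martinsson [8] obtained $O(\varepsilon^{-1}\sqrt{n\log n})$ with probability $1-\varepsilon$.

The best lower bound was $\Omega(n^{1/3})$; see [5, 8]. Chapuy and Perarnau conjectured that $n^{1/2}$ is sharp up to subpolynomial factors. Martinsson [8, Problem 1.5] asked for any bound $\omega(n^{1/3})$. Szykuła's 2026 survey lists $\operatorname{rt}(A)=\Theta(\sqrt n)$ whp as an open conjecture [10, Conjecture 16].

### The new result

**Theorem.** *For every fixed $\varepsilon>0$, whp*
$$\sqrt n\,e^{-22\sqrt{\log n}}\ \le\ \operatorname{rt}(A)\ \le\ \Bigl(\pi\sqrt{2/\log 2}+\varepsilon\Bigr)\sqrt n .$$

Here $\pi\sqrt{2/\log2}=5.336\ldots$. The theorem proves the conjecture of Chapuy and Perarnau, solves Martinsson's problem, and proves the upper half of Conjecture 16 in [10]. It does not prove the lower half, $\Omega(\sqrt n)$: a factor $e^{O(\sqrt{\log n})}$ remains.

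### Method

Cerbai and Claesson [4] count a non-uniform family of maps by giving the nodes of a functional digraph different sorts and growing the digraph from its recurrent part, one branch at a time. Their construction is a relative of the Foata–Fuchs bijection and of Aldous's line-breaking construction. We apply this idea to the maps induced by words.

For the upper bound, the sort of a node is its phase in a periodic word. We prescribe a small recurrent part and append branches that keep the height small. Periodic words and the suggestion of a continuum-tree limit come from [5]. Finishing by pairwise merging comes from [8].

The lower bound also builds unions of paths branch by branch and counts their attachments. It combines this with grammar compression and with a count of compatible witnesses, in the spirit of the deletion method [6].

We use two known facts.

**Fact A** ([8, Theorem 1.3]). Whp, every two states of $A$ are sent to a common state by some word of length at most $3\log_2n$.

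**Fact B** ([1], with the Chung–Kennedy formula; see [3]). Let $\eta_1<\eta_2<\cdots$ be a Poisson process of intensity $t\,dt$ on $(0,\infty)$. Start with the segment $[0,\eta_1]$, rooted at $0$. For $i\ge2$, attach the segment $(\eta_{i-1},\eta_i]$ at an independent uniform point $\zeta_i\in[0,\eta_{i-1}]$. The height $H$ of the resulting tree is distributed as twice the maximum of a standard Brownian excursion, and
$$\Pr(H\le 2y)=\sqrt2\,\pi^{5/2}y^{-3}\sum_{j\ge1}j^2e^{-\pi^2j^2/(2y^2)}.$$
In particular, $\Pr(H\le x)\ge e^{-2\pi^2/x^2}$ for $0<x\le1$.

## 2. The upper bound

Fix $C>\pi\sqrt{2/\log2}$. Choose a prime $m\in[\sqrt{\log n},2\sqrt{\log n}]$, and put
$$N=nm,\qquad p=\lceil\log^{20}n\rceil,\qquad D=\lceil\sqrt n/\log^4n\rceil .$$
Let $\mathcal W$ contain one word from each rotation class of nonconstant words of length $m$. Then $|\mathcal W|=(2^m-2)/m=n^{o(1)}$.

A *sort* is a pair $(w,i)\in\mathcal W\times\mathbb Z_m$, and $i$ is its *phase*. A *node* is a state together with a sort. Define
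$$F(z,w,i)=(zw_{i+1},w,i+1).$$
Nodes of different sorts read different words in their next $m$ steps.

For each $w$, choose $p$ independent uniform nodes among the $N$ nodes $(\cdot,w,\cdot)$, and mark them $1,\dots,p$. The *skeleton* $\Sigma_w$ is the union of their forward orbits. Its *shape* is its isomorphism class as a marked digraph. Call the skeleton *good* if:

- it has at least $\sqrt{pN}$ nodes;
- it has at most $\sqrt N/p$ cyclic nodes;
- each of its nodes reaches a cycle within $C\sqrt n+p$ steps.

In the *ideal model*, the state coordinates of all values of $F$ are instead independent and uniform.

**Lemma 1.** *In the ideal model, whp some skeleton is good.*

*Proof.* Take the first $p$ segments in Fact B. Put $l_i=\lceil\eta_i\sqrt N\rceil$ and $j_i=\lceil\zeta_i\sqrt N\rceil$. Let $\mathcal E$ be the event that the tree formed by these segments has height at most $C/\sqrt m$, that $\sqrt p\le\eta_p\le2\sqrt p$, and that these $2p-1$ integers are distinct.

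The second condition fails with probability $e^{-\Omega(p)}$, since $\eta_p^2/2$ is a sum of $p$ standard exponentials. The probability that the second holds and the third fails is $O(p^2/\sqrt N)$. Hence
$$\Pr(\mathcal E)\ge(1-o(1))e^{-2\pi^2m/C^2}.$$

The vector $(\eta,\zeta)$ has density $\eta_pe^{-\eta_p^2/2}$ on its support. So, writing $S=l_p$, each value of $(l,j)$ contributes at most
$$(2+o(1))\sqrt p\,N^{1/2-p}e^{-S^2/2N}\tag{1}$$
to $\Pr(\mathcal E)$.

A value of $(l,j)$ occurring on $\mathcal E$ defines a marked tree on $[S]$. The parent of $l_{i-1}+1$ is $j_i$, the parent of every other $u>1$ is $u-1$, and $l_i$ has mark $i$. Join node $1$ by an edge to a new cycle of length $c\le\sqrt N/p$, where $m\mid c$. Rounding changes the length of each portion of a segment by less than $1$, so the resulting shape is good. Different triples $(l,j,c)$ give different shapes.

Such a shape has $m$ consistent assignments of phases. In each assignment, phase $i$ has $S_i=(S+c)/m+O(p)$ nodes. With $(n)_r$ denoting the falling factorial, the probability of the shape is therefore
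$$mN^{-p}\prod_i\frac{(n)_{S_i}}{n^{S_i}}=(1+o(1))\,mN^{-p}e^{-S^2/2N}.$$
Sum over $c$ and compare with (1). Each skeleton is good with probability at least $p^{-2}e^{-2\pi^2m/C^2}$. The ideal skeletons are independent, $2\pi^2/C^2<\log2$, and $\log p=o(m)$. The lemma follows. ∎

Now explore the real skeletons one after another, branch by branch. A *move* either chooses a marked node or applies $F$ to the current node. A branch ends when it reaches a previously visited node. A move is *fresh* if it chooses a marked node or uses an unrevealed edge of $A$. Otherwise it is *stale*.

A state is *plain* if exactly one visited node lies over it and the move out of that node has been made. Thus a plain state has exactly one revealed outgoing edge. All other visited states are *special*.

**Lemma 2.** *Whp some real skeleton is good, and the exploration ends with at most $n^{0.04}$ special states.*

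*Proof.* A *collision* is a fresh move that lands on a visited state $z$. It is *dangerous* if, just before the move, a special state can be reached from $z$ along at most $m$ revealed edges.

Consider a collision that is not dangerous. If the arriving node has the sort already present at $z$, the branch ends. Otherwise the two sorts read different words in their next $m$ steps. The branch then follows the old orbit for fewer than $m$ stale moves before making a fresh move. The states it passes were plain and carried sorts different from its own. So every node it visits is new, and at most $m$ states become special.

Stale moves occur only in such stretches, up to the first dangerous collision. After $c$ collisions, none dangerous, there have therefore been at most $mc$ stale moves, and there are at most $mc+1$ special states. The revealed graph also satisfies $\sum_z(\operatorname{indeg}z-1)_+\le c$. Thus at most $(m+1)(2mc+1)$ landing states would make the next fresh move dangerous.

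Stop after $n^{0.51}$ moves. By Markov's inequality there are whp at most $n^{0.03}$ collisions. While this bound holds, each move has probability at most $n^{-0.96}$ of being the first dangerous collision. So whp there is none.

For each move, record its phase and whether it reaches a new node or, if not, which old node. At fresh moves this record has the same conditional law as in the ideal model. At each of the at most $n^{0.04}$ stale moves, the real record says "new", and the ideal record does so with probability at least $1-n^{-0.49}$. The two records can therefore be coupled to agree whp.

Finally, the ideal exploration finishes within $n^{0.51}$ moves whp. Indeed, it has $n^{o(1)}$ branches, and each is longer than $n^{0.505}$ with probability at most $\exp(-n^{0.01-o(1)})$. The record determines the shapes, so Lemma 1 applies. ∎

**Proof of the upper bound.** Condition on an exploration as in Lemma 2, and fix $w$ with $\Sigma_w$ good. The unrevealed heads are still independent and uniform. From now on consider only nodes $(\cdot,w,\cdot)$. Call a node *open* if its edge is unrevealed.

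Among any $m$ consecutive nodes of an orbit outside $\Sigma_w$, one is open or lies over a special state. Otherwise the orbit would follow an explored orbit of a different sort for $m$ steps, which is impossible.

Suppose the first $D+1$ nodes of an orbit are distinct and outside $\Sigma_w$. At most $mn^{0.04}$ nodes lie over special states, so at least $D/(2m)$ of the first $D$ nodes are open. They use at least $D/(2m^2)$ distinct unrevealed edges.

Each phase of $\Sigma_w$ has at least $\sqrt{pN}/m-p$ nodes. So each unrevealed edge, on its first use, leads into $\Sigma_w$ with probability at least $\frac12\sqrt{p/N}$. For a given initial node, the supposed event therefore has probability at most
$$\exp\Bigl(-\frac D{4m^2}\sqrt{p/N}\Bigr)\le e^{-\log^4n}.$$
Hence, whp, after $D$ steps every orbit is in $\Sigma_w$ or on a cycle of length at most $D$ outside $\Sigma_w$.

Let $X$ be the number of open nodes on such cycles. For an open node $\omega$, let $B_\omega$ be the set of nodes whose orbit has $\omega$ as its first open node. These sets are disjoint and are determined by the exploration. If $\omega$ returns to itself within $D$ steps, one of the at most $D$ unrevealed edges on the way has its head among the states of $B_\omega$. Thus
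$$\mathbb EX\le\sum_\omega D|B_\omega|/n\le mD.$$
Whp $X\le m^2D$. By the observation on $m$ consecutive nodes, these cycles then contain at most $m(X+mn^{0.04})=O(\sqrt n/\log^2n)$ nodes.

Let $j=\lceil(C\sqrt n+p+D)/m\rceil$. The word $w^j$ takes every node of phase $0$ to a cycle of $\Sigma_w$ or to one of these short cycles. Its image therefore has size $O(\sqrt n/\log^2n)$. By Fact A, a further $O(\sqrt n/\log n)$ letters merge this image, one pair at a time. Hence $\operatorname{rt}(A)\le(C+o(1))\sqrt n$ whp. ∎

## 3. The lower bound

We reset the notation:
$$k=\lceil\sqrt n\rceil,\qquad R=\lceil e^{\sqrt{\log n}}\rceil,\qquad Q=\lceil2000\log n\rceil,\qquad L=\sqrt n\,R^{-21}.$$
Note that $R$ exceeds every fixed power of $\log n$. We show that whp no word of length at most $L$ is a reset word.

We bound by induction the number of pairs that a word can merge. Each word is cut into factors that are shorter or have shorter descriptions. Hiding one edge of a trajectory near the beginning of a factor makes its position there uniform, so the bound for that factor applies. Doing this for many trajectories at once pays for the union bound over words. The main task is to ensure that the hidden edges are not used elsewhere.

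A word $v$ of length $\ell$ has *times* $0,\dots,\ell$. *Step* $t$ goes from time $t-1$ to time $t$. The *thread* from state $z$ at time $s$ is given by $x_s=z$ and $x_t=x_{t-1}v_t$. Its edge at step $t$ is $e_t(x)=(x_{t-1},v_t)$. Two threads *meet* at time $t$ if $x_t=y_t$. When $s$ is fixed, we identify a thread with its starting state.

### 3.1 Cutting a word

Let $\mathcal K_K$ be the set of factors of words of length at most $n$ that can be built from letters by at most $K$ concatenations, where earlier results may be reused. For $1\le K\le L$ we have $|\mathcal K_K|\le n^{5K}$. Every word of length $\ell$ belongs to $\mathcal K_\ell$.

Consider a pair $(v,K)$ with $v\in\mathcal K_K$ and $1\le K\le\ell=|v|\le L$. Put
$$q=KR^2,\qquad p=200q.$$
The pair is a *leaf* if $\ell\le2$. Otherwise we define at most $2R$ disjoint runs of consecutive steps, called *markers*, each with designated *cut steps*.

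**Case $K\le R^4$.** Each step whose number is divisible by $\lceil\ell/R\rceil$ is a marker and is its own cut step.

**Case $K>R^4$.** Put $h=\lceil R^2\ell/K\rceil$. A factor is *rare* if it occurs at most $h$ times in $v$, and *frequent* otherwise. Parse $v$ into *pieces* by repeatedly removing the shortest nonempty prefix that is rare, has length $h$, or is all that remains. At most $\ell/h+1$ pieces are frequent.

Scanning from the left, choose a maximal family of disjoint *blocks*, each consisting of $Q$ consecutive rare pieces. A block has length at most $Qh\le\ell/R$. Divide $[0,\ell)$ into $R$ equal intervals. The markers are the first and last blocks starting in each interval. The cut steps of a marker are the last steps of its $Q$ pieces.

In both cases, write the markers in order as time intervals $M_i=[\alpha_i,\beta_i]$, for $1\le i\le r$. Put $\alpha_0=\beta_0=0$ and $\beta_{r+1}=\ell$. For $0\le i\le r$, let
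$$E_i=[\alpha_i,\beta_{i+1}],\qquad C_i=(\beta_i,\beta_{i+1}].$$
The $i$th *child* of $v$ is the factor on $E_i$. We denote its length by $\ell_i$ and keep the parent's numbering of times. The sets $C_i$ partition $(0,\ell]$. Each step belongs to at most two children, so $\sum_i\ell_i\le2\ell$.

**Lemma 3.** *Each child belongs to some $\mathcal K_{K_i}$ with $1\le K_i\le\ell_i$, where either $\ell_i\le2$ or $K_i\ell_i\le3K\ell/R$.*

*Proof.* If $K\le R^4$, or if the child's two end markers start in the same one of the $R$ intervals, then $\ell_i\le\max(2,3\ell/R)$. Take $K_i=\min(K,\ell_i)$.

Otherwise the child contains no block except its end markers. It therefore has at most $Q(\ell/h+4)$ pieces. There are at most $\ell/h\le K/R^2$ frequent words of each length, and factors of frequent words are frequent. So $O(KR^{-2}\log n)$ concatenations build all frequent words whose length is a power of two.

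A piece without its last letter is frequent or empty. Each piece thus needs $O(\log n)$ further concatenations. The total is $O(KR^{-2}\log^2n)$, so we may take $K_i=\min(\lfloor K/R\rfloor,\ell_i)$. ∎

Iterating gives a tree determined by $(v,K)$. Since $K\ell\le n$, its height is at most $2\sqrt{\log n}$.

### 3.2 Cut edges are rarely covered

**Lemma 4.** *Whp, $A$ has the following property for every $(v,K)$ and every marker $M$. Let $Z$ be a union of at most $p$ paths labelled by factors of $v$. Let $x$ be a random thread on $M$, with any distribution satisfying:*

1. *the edge of $x$ at a cut step is never used by $x$ at an earlier step of $M$;*
2. *$\Pr(x_j=z)\le\rho$ for all $j\in M$ and $z\in[n]$.*

*Then, for an independent uniform cut step $t$ of $M$,*
$$\Pr(e_t(x)\in Z)\le\tfrac1{100}+\rho R^7\ell .$$

*Proof.* If $K\le R^4$, then $Z$ has at most $p\ell\le R^7\ell$ edges, and the claim follows. Assume $K>R^4$. Then $ph\le400R^4\ell$.

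For a set $\mathcal S$ of threads on $M$, define
$$\operatorname{ex}(\mathcal S)=\sum_{z\text{ visited by }\mathcal S}\bigl(\operatorname{indeg}_{Z\cup\mathcal S}(z)-1\bigr)_+ .$$
We first show that whp, for all choices of $v,K,M,Z$ and all $|\mathcal S|\le p$,
$$\operatorname{ex}(\mathcal S)\le8p\log n.\tag{2}$$

Fix the starting states and labels of all the paths. Reveal $\mathcal S$ first and then $Z$. Each unit counted by $\operatorname{ex}$ requires a newly revealed edge whose head is an already visited state of $\mathcal S$. There are at most $2p\ell$ trials, each with conditional success probability at most $p(Qh+1)/n$. The product of these two numbers is at most $p$, because $\ell\le L$.

So (2) fails with probability at most $(e/(8\log n))^{8p\log n}\le n^{-8p}$. For a given $K$ there are at most $n^{5p}$ choices of $v$, $M$, starting states and labels. A union bound proves (2).

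Now fix $A$ satisfying (2), and fix $Z$. Starting from $\mathcal S=\emptyset$, add a thread whenever doing so increases $\operatorname{ex}$ by more than $8\log n$. By (2), this process stops with $|\mathcal S|<p$. Let $Y$ consist of the states contributing to $\operatorname{ex}(\mathcal S)$ and the starting states of the paths of $Z$. Then $|Y|\le9p\log n$. Since no further thread can be added, every thread $x$ on $M$ that avoids $Y$ satisfies
$$\sum_{z\text{ visited by }x}\bigl(\operatorname{indeg}_{Z\cup x}(z)-1\bigr)_+\le8\log n.\tag{3}$$

Take such a thread satisfying condition 1. Assign the states $x_{t'},\dots,x_{t-1}$ to the piece on $[t',t]$. Call the piece *clean* if all these visits are first visits of $x$ within $M$.

In a piece that is not clean, the first repeated visit is reached by an edge that $x$ has not used before. Indeed, that edge is either a cut edge or leaves a state visited for the first time. Each such edge adds one to the sum in (3), except possibly the first edge entering the initial state of $x$. So at most $8\log n+1$ pieces are not clean.

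Clean pieces have disjoint sets of states. By (3), at most $8\log n$ of them contain a state of indegree at least two in $Z\cup x$. Thus at most $16\log n+1\le Q/100$ pieces in all contain such a state.

Consider any other piece, and suppose its cut edge $e_t(x)$ lies on a path of $Z$. Follow that path and $x$ backwards. Inside the piece the path cannot start, since $x$ avoids $Y$. Nor can it separate from $x$, since that would give a state of indegree at least two. So it contains the whole piece. The piece is rare, so $x_t$ belongs to a set of at most $ph$ states determined by $Z$ and $t$.

Adding the probability that $x$ visits $Y$ gives
$$\Pr(e_t(x)\in Z)\le\tfrac1{100}+\rho ph+\rho|Y|(Qh+1)\le\tfrac1{100}+\rho R^7\ell.\qquad∎$$

### 3.3 Defects

Two threads that eventually meet may also use the same edge at different times. This happens, for example, when the word has periodic parts. We encode the obstruction as a property of a single thread.

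A *frame* is a triple $(v,K,U)$, where $U$ is a set of times. Let $T$ consist of the times $t-1$ and $t$ for all cut steps $t$ of $(v,K)$. For a leaf, put $T=\emptyset$. The $i$th child frame consists of the $i$th child, $K_i$, and $(U\cup T)\cap E_i$.

We consider only frames $(u,|u|,\emptyset)$ with $1\le|u|\le L$, and their descendants. These satisfy $|T|\le4RQ$ and $|U|\le R^{3/2}$.

Let $\tau\in(0,\ell]$. Recursively, a pair of distinct times is *tested at $\tau$* if either:

- it intersects $U\cup T$; or
- it lies in $E_i$, where $\tau\in C_i$, and is tested at $\tau$ in the $i$th child frame.

We need two consequences of this definition.

**(T1)** If $\tau\in C_i$, a pair in $E_i$ is tested at $\tau$ in the parent if and only if it is tested at $\tau$ in the child.

**(T2)** For a step $t$, let $\Pi_t$ be the set of pairs $\varphi<\sigma$ with $\varphi<t$ that are tested at some $\tau\ge t$. Then $|\Pi_t|\le R^3\ell$.

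The first is immediate. For the second, such a pair intersects either $U$ or the set $T$ of a frame in the tree containing both $\varphi$ and $\tau$. That frame contains step $t$. At most $2^{2\sqrt{\log n}+1}\le R^{3/2}$ frames in the tree contain this step. Hence $|\Pi_t|\le R^{3/2}(1+4RQ)\ell\le R^3\ell$.

**Definition.** A thread $x$ starting at time $s$ has a *defect at time $\tau$* if there are times $s\le\varphi<\sigma\le\tau$, with $\{\varphi,\sigma\}$ tested at $\tau$, such that:

- the thread $y$ from state $x_\varphi$ at time $\sigma$ first meets $x$ at time $\tau$;
- $x_i\ne y_j$ whenever $s\le i\le\tau$, $\sigma<j\le\tau$, and $\{i,j\}$ is a pair tested at $\tau$.

We call $y$, restricted to $[\sigma,\tau]$, the *side path*. The case $\sigma=\tau$ is allowed.

**Lemma 5.** *Let $x$ and $y$ be distinct threads starting at time $s$.*

*(a) If $x_\varphi=x_\sigma$, where $\varphi<\sigma$ and $\{\varphi,\sigma\}$ intersects $T$, then $x$ has a defect at $\sigma$.*

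*(b) If $x$ and $y$ first meet at $\tau$ and neither has a defect at $\tau$, then $x_i\ne y_j$ for every pair $\{i,j\}\subseteq[s,\tau]$ tested at $\tau$.*

*Proof.* For (a), use a side path of length zero. For (b), choose a counterexample with $\sigma=\max(i,j)$ as large as possible. After possibly exchanging $x$ and $y$, it reads $x_\varphi=y_\sigma$ with $\varphi<\sigma$. By maximality, $y$ on $[\sigma,\tau]$ is a side path for a defect of $x$ at $\tau$, a contradiction. ∎

Fix a frame and a starting time $s$. Let $c(z)$ be the number of threads from time $s$ that meet the thread from $z$, including itself. Let $d$ be the number of threads from time $s$ that have a defect. Put
$$f=\sum_z\min(k,c(z)),\qquad g=d+f/k .$$
At most $f/k$ states have $c(z)>k$.

These definitions also make sense when some edges of $A$ are deleted. A thread then stops at a missing edge, and a defect requires both its paths to exist up to time $\tau$. Meeting is still an equivalence relation. Deleting edges cannot increase $c(z)$, $d$, $f$ or $g$.

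### 3.4 Counting witnesses

Fix a frame that is not a leaf, a starting time $s$, and a child $i$. We use two kinds of *witness*, each consisting of two paths ending at a time $\tau\in C_i$.

- A *single witness* is a thread $x$ from time $s$ whose first defect is at $\tau$. We fix one side path $y$ for this defect.
- A *double witness* is an ordered pair of distinct threads $(x,y)$ from time $s$ that first meet at $\tau$, neither having a defect at any time up to $\tau$.

The *support* of a witness is the set of edges of its two paths up to time $\tau$.

For the rest of this subsection assume $i\ge1$ and $s\le\alpha_i$. Let $t$ be a cut step of $M_i$, so that $s<t<\tau$. The *hidden edges* of a witness are $e_t(x)$ and, for a double witness, also $e_t(y)$.

**Each hidden edge occurs exactly once along the two paths of its witness.** Suppose first that $e_t(x)=e_j(x)$ with $j\ne t$ and $j\le\tau$. Then $x_{t-1}=x_{j-1}$, and Lemma 5(a) gives a defect before $\tau$, which is impossible. Suppose next that $e_t(x)=e_j(y)$. Then $x_t=y_j$. Here $j\ne t$, because the paths first meet at $\tau$. The pair $\{t,j\}$ is tested, contradicting the definition of a side path or Lemma 5(b). For a double witness the same arguments apply to $e_t(y)$.

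A sequence of witnesses is *$t$-compatible* if no hidden edge of one term lies in the support of another. The next two lemmas bound the number of such sequences from below and from above.

**Lemma 6.** *Assume the property in Lemma 4. Let $\mathcal P$ be a family of witnesses of one kind. Suppose that, for every $j\in M_i$ and $z\in[n]$, at most $\mu$ witnesses have $x_j=z$. For double witnesses, suppose the same for $y_j=z$. If $|\mathcal P|\ge100R^7\ell\mu$, then for some cut step $t$ of $M_i$ there are at least $(|\mathcal P|/2)^q$ $t$-compatible sequences in $\mathcal P^q$.*

*Proof.* Call an edge *busy* if it lies in the supports of at least $2|\mathcal P|/p$ witnesses. Let $Z$ be the union of the supports of $p/2$ independent uniform witnesses. Each busy edge lies in $Z$ with probability at least $1/2$.

For every $Z$, Lemma 4 with $\rho=\mu/|\mathcal P|$ shows that a uniform witness, at a uniform cut step, has a hidden edge in $Z$ with probability at most $0.04$. So for some $t$, at most $0.08|\mathcal P|$ witnesses have a busy hidden edge. Discard them.

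Among the remaining witnesses, draw an arrow $\omega\to\omega'$ if a hidden edge of $\omega$ lies in the support of $\omega'$, including loops. All outdegrees are at most $4|\mathcal P|/p$. Discard the at most $|\mathcal P|/4$ witnesses of indegree greater than $16|\mathcal P|/p$.

At least $0.67|\mathcal P|$ witnesses remain, and each is adjacent to at most $20|\mathcal P|/p=|\mathcal P|/(10q)$ of them. Choosing terms successively leaves at least $|\mathcal P|/2$ choices at each of the $q$ stages. ∎

**Lemma 7.** *Whp the following holds for all frames, all $s,i,t$ as above, and all integers $1\le\gamma\le2n$. Suppose the $i$th child frame, with starting time $t$, has $g\le\gamma$. Then:*

*(a) There are at most $\bigl(e(\gamma+R^3\ell k)\bigr)^q$ $t$-compatible sequences of $q$ single witnesses.*

*(b) A family of double witnesses in which each $x$ has at most $2k$ partners $y$ has at most $(3ek\gamma)^q$ $t$-compatible sequences of length $q$.*

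*Proof.* We use the following counting principle. Take a tuple of $j$ starting states and reveal their threads from time $s$ to time $t-1$. Require their edges at step $t$ to be distinct and still unrevealed. Reveal all other edges, and call the resulting partial automaton $B$. The $j$ missing heads are independent and uniform.

Suppose a fixed rule, depending only on the tuple and $B$, allows at most $b$ tuples of heads. Call the starting tuple *accepted* if the requirement holds and its actual heads are allowed. Each of the $n^j$ starting tuples is accepted with probability at most $b/n^j$. Therefore
$$\mathbb E[\text{number of accepted tuples}]\le b.\tag{4}$$

Below, $c_B$ and $g_B$ refer to the child frame in $B$, with starting time $t$. Our rules allow nothing if $g_B>\gamma$.

*Rule for (a).* Use $q$ starting states. For a thread $x$ in the tuple, allow the head $z$ if at least one of the following holds in $B$:

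1. the thread from $z$ at time $t$ has a defect in the child frame, or $c_B(z)>k$;
2. $c_B(z)\le k$, and this thread meets, by the end of the child, the thread from $x_\varphi$ at time $\sigma$, for some $(\varphi,\sigma)\in\Pi_t$ with $\varphi\ge s$.

The first condition allows at most $\gamma$ heads. Threads that meet a given thread also meet each other, so the second allows at most $k|\Pi_t|$ heads. By (T2), we may take $b=(\gamma+R^3\ell k)^q$ in (4). Let $N_*$ be the number of accepted tuples.

*Rules for (b).* For $I\subseteq[q]$, use starting states $x^{(j)}$ for all $j\in[q]$ and $y^{(j)}$ for $j\notin I$. For $j\in I$, allow a head $z$ of $x^{(j)}$ if $c_B(z)>k$. For $j\notin I$, allow a pair of heads $(z,z')$ if $c_B(z)\le k$ and their threads meet in the child in $B$.

Let $N_I$ be the number of accepted tuples. By (4), $\mathbb EN_I\le\gamma^{|I|}(k\gamma)^{q-|I|}$. Hence $\sum_I(2k)^{|I|}N_I$ has expectation at most $(3k\gamma)^q$.

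By Markov's inequality, with probability at least $1-2e^{-q}$,
$$N_*\le\bigl(e(\gamma+R^3\ell k)\bigr)^q,\qquad\sum_I(2k)^{|I|}N_I\le(3ek\gamma)^q.\tag{5}$$
For a given $K$, the number of choices of $v,U,s,i,t,\gamma$ is at most $n^{5K+R^{3/2}+5}\le e^{q/2}$. Since $\sum_{K\ge1}e^{-KR^2/2}=o(1)$, whp (5) holds for all choices.

It remains to relate compatible sequences to accepted tuples. In a compatible sequence, each hidden edge occurs just once along all the paths. So the requirement in the counting principle holds, and all other steps of these paths survive in $B$. Also $g_B\le\gamma$, by monotonicity.

For (a), consider a single witness with defect pair $(\varphi,\sigma)$. If $\varphi\ge t$, then (T1) shows that the thread from its head has a defect in the child frame in $B$. If $\varphi<t$, then $(\varphi,\sigma)\in\Pi_t$, and the thread from its head meets the side path in $B$. In either case the head is allowed. So there are at most $N_*$ compatible sequences.

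For (b), take a compatible sequence and start with $I=\emptyset$. Whenever some $j\notin I$ has $c_B(x^{(j)}_t)>k$, add $j$ to $I$, drop $y^{(j)}$ from the tuple, and restore its hidden edge to $B$. Restoring edges cannot decrease $c_B$. So, when this process stops, the reduced tuple is accepted by the rule for $I$. Each reduced tuple comes from at most $(2k)^{|I|}$ sequences. Now apply (5). ∎

### 3.5 The induction

**Proposition 8.** *Whp, every frame of length $\ell$ whose tree has height at most $j$ satisfies, at every starting time,*
$$g\le200^jR^9\ell k .$$

*Proof.* First consider leaves. With probability $1-O(1/n)$, the seven words of length at most two send a given state to distinct states. Such a state has no defect in any leaf frame. Two given distinct states are merged by one of these words with probability $O(1/n)$. Thus $\mathbb Eg=O(k)$ for each leaf frame. There are only boundedly many leaf frames, so whp all satisfy the claim.

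Fix $A$ with this property and the properties in Lemmas 4 and 7. We induct on $j\le2\sqrt{\log n}$. Consider a frame that is not a leaf and a starting time $s$. By induction, its $i$th child satisfies
$$g\le\gamma_i:=200^{j-1}R^9\ell_ik$$
at every starting time. Since $200^j\le R^{11}$, we have $\gamma_i\le2n$.

At each time, partition the threads from time $s$ into *clusters* according to their current state. These partitions become coarser with time. We can therefore order the threads so that every cluster, at every time, is an interval.

Let $\mathcal N$ be the set of ordered pairs of threads that belong to the same final cluster and whose distance in this order is between $1$ and $k$. A thread $x$ has at least $\min(k,c(x)-1)$ and at most $2k$ partners in $\mathcal N$. Hence
$$f\le n+|\mathcal N|.\tag{6}$$

Call a thread *exposed* at a given time if it is among the first $k$ or last $k$ members of its cluster. An exposed thread is also exposed at all earlier times. If a pair in $\mathcal N$ first meets at $\tau$, both its threads are exposed at time $\tau-1$.

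Let $\mathcal D$ be the set of defective threads that are exposed at the time just before their first defect. Every other defective thread has $c>k$, so
$$d\le|\mathcal D|+f/k.\tag{7}$$
Let $\mathcal N'$ consist of the pairs in $\mathcal N$ that are double witnesses for some child. Every other pair in $\mathcal N$ has a member in $\mathcal D$, so
$$|\mathcal N|\le|\mathcal N'|+4k|\mathcal D|.\tag{8}$$

Split $\mathcal D$ and $\mathcal N'$ into families $\mathcal D_i$ and $\mathcal N'_i$ of witnesses for the individual children. There are two cases.

*Case $i=0$ or $s>\alpha_i$.* If either family is nonempty, then $s\in E_i$. Apply the child's bound at starting time $s$, together with (T1). This gives $|\mathcal D_i|\le\gamma_i$ and $|\mathcal N'_i|\le2k\gamma_i$.

*Case $i\ge1$ and $s\le\alpha_i$.* The threads in $\mathcal D_i$ and both threads of each pair in $\mathcal N'_i$ are exposed throughout $M_i$. So we may use Lemma 6 with $\mu=2k$ for $\mathcal D_i$ and $\mu=4k^2$ for $\mathcal N'_i$. Comparing its lower bound with Lemma 7 gives
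$$|\mathcal D_i|\le\max\{200R^7\ell k,\ 2e(\gamma_i+R^3\ell k)\},$$
$$|\mathcal N'_i|\le\max\{400R^7\ell k^2,\ 6ek\gamma_i\}.$$

Put $\Gamma=\sum_i\gamma_i\le2\cdot200^{j-1}R^9\ell k$. Summing over the at most $2R+1$ children yields
$$|\mathcal D|\le6\Gamma+O(R^8\ell k),\qquad|\mathcal N'|/k\le17\Gamma+O(R^8\ell k),$$
with absolute implied constants. By (6)–(8),
$$g\le9|\mathcal D|+2|\mathcal N'|/k+2k\le88\Gamma+O(R^8\ell k)\le200^jR^9\ell k.\qquad∎$$

**Proof of the lower bound.** Apply Proposition 8 to the frames $(u,|u|,\emptyset)$ with starting time $0$. Whp every nonempty word $u$ of length at most $L$ satisfies
$$g\le R^{20}Lk\le2n/R<n.$$
A reset word has $c(z)=n$ for every $z$, and hence $g\ge n$. So whp
$$\operatorname{rt}(A)>L\ge\sqrt n\,e^{-22\sqrt{\log n}}.$$
This completes the proof of the theorem. ∎
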